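\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dz}[1]{\Vert #1\Vert_{\Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Disjointness of polygonal billiards]{Every flow is disjoint from the generic polygonal billiard}
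\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The billiard flow in a generic polygon is weakly mixing and has zero entropy, so neither eigenvalues nor entropy distinguish two such flows. We show that every measure preserving flow is disjoint from the billiard flow in a generic $n$-gon. It follows that there are continuum many triangles whose billiard flows are weakly mixing and pairwise non-isomorphic, even after a change of speed. Moreover, the generic polygon is disjoint from every translation flow, and from every triangle outside an explicit set of Hausdorff dimension zero. In the appendix, we prove that every transformation is disjoint from the generic billiard map.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper concerns the isomorphism problem for billiards in polygons. The billiard flow in a polygon $P$ moves a point along straight lines, with mirror reflection at the sides. It preserves the Liouville measure on the three dimensional phase space $P\times S^1$. Kerckhoff, Masur and Smillie \cite{KMS} proved that this flow is ergodic for a generic polygon, and Chaika and Forni \cite{CF} proved that it is weakly mixing. By the recent preprints \cite{O1,O2}, both properties hold for every triangle with an angle that is an irrational multiple of $\pi$. The entropy is always zero \cite{Ka87}.

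None of these properties tells two tables apart. As far as we know, it has been open whether there are even two ergodic polygonal billiard flows that are not isomorphic. For comparison, the flows of dispersing billiards are Bernoulli \cite{GO}, so they are all isomorphic up to a change of speed. We show that polygons behave in the opposite way.

A {\em joining} of two measure preserving flows is a measure on the product space that is invariant under the product flow and projects to the two given measures. The flows are {\em disjoint} if the product measure is their only joining \cite{Fu}. Disjoint flows have no nontrivial common factor. Del Junco \cite{dJ} showed that a given ergodic transformation is disjoint from the generic one. Analogous results hold for almost every interval exchange \cite{Cha}, and for non-classical exchanges and vertical flows of quadratic differentials \cite{CG}.

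Throughout, $\cP$ is either the space of $n$-gons up to similarity, for a fixed $n\geqslant3$, or the space of right triangles up to similarity. A property holds for {\em generic} $P$ if it holds on a dense $G_\delta$ subset of $\cP$. All systems act on standard probability spaces.

\begin{theorem}\label{main}
Let $\psi$ be a measure preserving flow. For generic $P\in\cP$, the billiard flow in $P$, run at any speed, is disjoint from $\psi$.
\end{theorem}

The flow $\psi$ may itself be a billiard flow. This answers the question above.

\begin{corollary}\label{cantor}
There is a set $\mathcal K\subset\cP$, containing a Cantor set inside every nonempty open set, with the following properties. The billiard flow in each $P\in\mathcal K$ is weakly mixing. The billiard flows in any two distinct members of $\mathcal K$, run at any two speeds, are disjoint. In particular, they are not isomorphic.
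\end{corollary}

One generic set can serve for uncountably many flows at once. Write $\dz{\cdot}$ for the distance to the nearest integer. Call a triangle with two angles $\pi\alpha$, $\pi\beta$ {\em Liouville} if $(\alpha,\beta)\notin\mathbb Q^2$ and for every $k$ there is $q\geqslant2$ with $\max(\dz{q\alpha},\dz{q\beta})<q^{-k}$. Liouville triangles form a set of Hausdorff dimension zero.

\begin{theorem}\label{all}
For generic $P\in\cP$, the billiard flow in $P$, run at any speed, is disjoint from
\begin{enumerate}
\item the flow in every direction on every compact translation surface, and
\item the billiard flow in every triangle that is not Liouville.
\end{enumerate}
\end{theorem}

Part (1) implies the theorems of \cite{KMS} and \cite{CF} on generic polygons. Part (2) is the only place where we use \cite{O1}.

\begin{remark}
Our results are about Baire category in $P$. We do not show that Lebesgue almost every pair of triangles is disjoint, nor that a triangle is determined by its flow.
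\end{remark}

In the appendix, we prove the analog of Theorem~\ref{main} for the billiard map, the first return of the flow to the boundary. It strengthens the generic topological weak mixing proved in \cite{BT}.

\begin{theorem}\label{map}
Let $T$ be an invertible measure preserving transformation. For generic $P\in\cP$, the billiard map of $P$ is weakly mixing and disjoint from $T$.
\end{theorem}

As in \cite{ZK,KMS,CF}, we approximate by rational polygons, whose flows decompose into flows on a translation surface. A non-ergodic system can be disjoint from all ergodic ones, provided that its components are sufficiently different from each other \cite{GW,GLR}. We show that rational billiards are of this kind: on any translation surface, the spectral type in almost every direction is singular to a measure given in advance. Results of this type were known for typical surfaces \cite{CG,CH}, for non-arithmetic Veech surfaces \cite[Appendix]{BF}, and for atomic measures \cite{CF}. These do not suffice for our purpose, so we give a full proof.

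The strategy of proving spectral singularity by moving rigidity times is from \cite{Cha}. As in \cite[Appendix]{CG}, we obtain the times from cylinders on renormalized surfaces. Our cylinders need not fill the surface, so they give only partial rigidity, as in \cite{Ka80}. If a fixed measure is compatible with all of these times, then a certain cohomology class is often close to a lattice. This is the situation of Veech's criterion for eigenvalues \cite{Ve,AF,CF}. We rule it out using the subharmonicity of the Hodge norm, found by Forni \cite{Fo}.

\subsection{Outline of the paper:}
In Section 2, we recall the unfolding of rational polygons. In Section 3, we set up the renormalization and find a surface with many cylinders in general position. In Section 4, we show that the periods of cylinders cannot resonate with a fixed measure. In Section 5, we deduce spectral singularity. In Section 6, we study joinings in families of flows. In Section 7, we prove Theorems~\ref{main} and~\ref{all} and Corollary~\ref{cantor}. The appendix treats the billiard map.

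%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polygons}\label{polygons}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We represent a point of $\cP$ by a simple polygon of area 1 with labelled vertices, whose first side starts at the origin and lies on the positive real axis. Then $\cP$ is a manifold of positive dimension. The unit speed billiard flow is denoted by $\varphi^P$. We regard the Liouville probability measure $m_P$ as a measure on the fixed space $\R^2\times S^1$.

Suppose that $P$ is {\em rational}, with angles $\pi p_i/q_i$ in lowest terms, and let $N(P)$ be the least common multiple of the $q_i$. The linear parts of the reflections in the sides generate a dihedral group $D$ of order $2N(P)$. For $v\in S^1$, let $m_{P,v}$ be the product of area on $P$ and the uniform measure on the orbit $Dv$. These measures are invariant, and $m_P=\int m_{P,v}\,dv$.

Gluing $2N(P)$ reflected copies of $P$ gives a translation surface $X_P$. For all but finitely many $v$, the flow $(\varphi^P,m_{P,v})$ is isomorphic to the straight line flow on $X_P$ in direction $v$. See \cite{ZK,MT}. By \cite{KMS}, the flow in almost every direction on any translation surface is ergodic.

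The directions of the sides of a polygon can be perturbed freely, since two side lengths can be adjusted to close it up. A right triangle is determined by one free angle. So for every $N_0$, the rational polygons for which $N(P)$ is a power of 2 larger than $N_0$ are dense in $\cP$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Renormalization}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In Sections 3--5, we fix a translation surface $X=(S,\omega)$ of genus $g$ and area 1. We say that the unit vector $e_x=(-x,1)/\sqrt{1+x^2}$ has {\em slope} $x$, and we write $\varphi^x$ for the flow in this direction. Let
\[
h_x=\frac{-x\Re\omega+\Im\omega}{\sqrt{1+x^2}}\in H^1(S,\R).
\]
Thus $h_x(\gamma)$ is the component along $e_x$ of the holonomy of $\gamma$.

\subsection{The Hodge norm:}
For $z=x+iy$ in the upper half plane, write $y=e^{-2t}$ and set
\[
X_z=g_tu_xX,\qquad g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
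\]
The holomorphic form of $X_z$ is $\omega_z=y^{-1/2}(\Re\omega+z\Im\omega)$, and $(X_z)_w=X_{x+yw}$. The {\em Hodge norm} $\Vert c\Vert_z$ of $c\in H^1(S,\R)$ is the $L^2$ norm of its harmonic representative on $X_z$. For example, $\Vert\Re\omega_z\Vert_z=1$.

The next lemma is a consequence of the variational formulas in \cite{Fo}. We include a short proof.

\begin{lemma}\label{hodge}
For $c\neq0$, the function $v(z)=\log\Vert c\Vert_z$ is real analytic and satisfies $\Delta v\geqslant2|\nabla v|^2$. It is $\frac12$-Lipschitz for the hyperbolic metric $|dz|/y$.
\end{lemma}

\begin{proof}
Choose a real symplectic basis of homology in which the $a$-periods of $c$ vanish and its $b$-periods are $(1,0,\dots,0)$. The period matrix $\tau(z)$ of $X_z$ in this basis is holomorphic in $z$, and $\Vert c\Vert_z^2$ is the first diagonal entry of $(\Im\tau(z))^{-1}$. Hence
\[
e^{-2v(z)}=\min\{\xi^{T}\Im\tau(z)\,\xi:\ \xi\in\R^g,\ \xi_1=1\}.
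\]
The right side is an infimum of positive harmonic functions. So $\Delta e^{-2v}\leqslant0$, which is the stated inequality. Harnack's inequality gives the Lipschitz bound.
\end{proof}

\subsection{The orbit closure:}
By \cite{EM,EMM}, the closure $\cM$ of $SL(2,\R)X$ is locally the unit area locus in a linear subspace defined over $\R$ in period coordinates. It carries an ergodic invariant probability measure $\mu$ in the Lebesgue class. For a bounded measurable set $E\subset\R$, write
\[
\Av_{E,T}\Phi=\frac1T\int_0^T\int_E\Phi(x+ie^{-2t})\,dx\,dt .
\]
By \cite[Theorem 2.10]{EMM},
\begin{equation}\label{equi}
\lim_{T\to\infty}\Av_{E,T}f(X_z)=|E|\int f\,d\mu\qquad\text{for all }f\in C_c(\cM).
\end{equation}
That theorem is stated for intervals, and the case of general $E$ follows by approximation.

Let $V\subset H^1(S,\R)$ be the projection to absolute cohomology of the real subspace defining $\cM$. Let $H$ be the smallest rational subspace containing $V$. It contains $\Re\omega$ and $\Im\omega$, and it defines a flat bundle over $\cM$. By \cite[Theorem 1.5]{Wr}, $H\otimes\mathbb C$ is the direct sum of the Galois conjugates of $V\otimes\mathbb C$, which are simple flat bundles with distinct characters. So $H$ has no nonzero proper rational flat subbundle. The kernel of the intersection form on $H$ is rational and flat, and it does not contain $\Re\omega$. Therefore $H$ is symplectic.

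Let $W\subset H_1(S,\R)$ be the Poincar\'e dual of $H$. The pairing of $H$ with $W$ is perfect. For $c\in H^1(S,\R)$, let $\pr c$ be the element of $H$ that agrees with $c$ on $W$. Set
\[
\Lambda=\{c\in H:\ c(\gamma)\in\Z\text{ for all }\gamma\in W\cap H_1(S,\Z)\},
\qquad
d_z(c)=\min_{n\in\Lambda}\Vert\pr c-n\Vert_z .
\]
The lattice $\Lambda$ is commensurable with $H\cap H^1(S,\Z)$. So the norm $\sys(z)$ of its shortest nonzero vector is bounded below as long as $X_z$ stays in a compact set.

We work off the self-intersection locus of $\cM$, which is a closed invariant null set. When $X_z$ is close to $Y\in\cM$, a period chart at $Y$ identifies the homology of $Y$ with that of $S$. At an orbifold point, we choose any lift to the chart. This identification preserves $H$, $W$ and $\Lambda$.

\subsection{Cylinders in general position:}

\begin{lemma}\label{cylinders}
There are $a>0$, a surface $Y\in\cM$, and non-horizontal cylinders $C_1,C_2,\dots$ on $Y$ of area greater than $a$, such that any $2g$ of their core classes $\gamma_1,\gamma_2,\dots$ span a subspace containing $W$.
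\end{lemma}

\begin{proof}
Every translation surface has a cylinder \cite{Ma}, and cylinders persist under small deformations. So there are $a>0$ and a nonempty open set $O\subset\cM$ in which every surface has a cylinder of area greater than $a$, with holonomy in a fixed compact subset of the upper half plane. Almost every $Y\in\cM$ has the following properties.
\begin{enumerate}
\item $g_tY\in O$ for arbitrarily large $t$.
\item The vertical flow on $Y$ is ergodic.
\item $\Re\omega_Y$ lies in no proper rational subspace of $H$.
\end{enumerate}
The first holds because $g_t$ is ergodic for $\mu$. The second follows from \cite{KMS} and the rotation invariance of $\mu$. The third holds because each of these countably many subspaces meets $V$ in a proper subspace. Fix such a $Y$.

By (1), $Y$ has cylinders $C_j$ of area greater than $a$ and circumference $\ell_j\to\infty$, at angle $O(\ell_j^{-2})$ to the vertical. In any fixed time, the vertical flow moves only an area $O(1/\ell_j)$ out of $C_j$. So every weak limit of the bounded functions $\one_{C_j}/\area(C_j)$ is invariant. By (2), it equals 1. If $\beta$ is a smooth closed form vanishing near the singularities, then integrating over the closed leaves of $C_j$ gives
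\[
\frac1{\ell_j}\int_{\gamma_j}\beta\longrightarrow\int_Y\Re\omega_Y\wedge\beta .
\]
Thus $\gamma_j/\ell_j$ converges to the dual of $\Re\omega_Y$. By (3), a rational subspace that contains infinitely many $\gamma_j$ contains $W$.

We can therefore choose a subsequence inductively, so that no term lies in a subspace that is spanned by earlier terms and does not contain $W$. Take $2g$ terms of this subsequence in order. The dimension of their span increases at each step until the span contains $W$. Since $\dim H_1=2g$, this happens within $2g$ steps.
\end{proof}

We fix $a$, $Y$ and these cylinders from now on.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resonance}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A {\em clock} is a family $c_x\in H^1(S,\R)$ that is either a fixed multiple of $h_x$ or independent of $x$. Clocks of the second kind are needed only in the appendix.

\begin{definition}\label{resonant}
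Fix a clock, a probability measure $\nu$ on $\R$, and $\rho>0$. A slope $x$ is {\em $\rho$-resonant} if the following holds. For every sequence of cylinders on $X$ with areas greater than $a$, circumferences $\ell_k\to\infty$ and slopes $x+O(\ell_k^{-2})$, the core classes $\gamma_k$ satisfy
\[
\liminf_{k\to\infty}\nu\{\lambda:\dz{\lambda c_x(\gamma_k)}\leqslant\eta\}\geqslant\rho\qquad\text{for every }\eta>0 .
\]
\end{definition}

\begin{theorem}\label{nonres}
Suppose that for $\nu$-almost every $\lambda$ and every integer $q\geqslant1$, the set $\{x:q\lambda\pr c_x\in\Lambda\}$ is finite. Then for every $\rho>0$, any measurable set of $\rho$-resonant slopes has measure zero.
\end{theorem}

The theorem follows from two propositions. The first says that resonance forces a multiple of the clock close to $\Lambda$. The second says that this rarely happens.

\begin{proposition}\label{attract}
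Given $\rho>0$, there are an integer $q\geqslant1$ and a neighborhood $U_1$ of $Y$ with the following property. If $x$ is $\rho$-resonant and $\eta>0$, then
\[
\nu\{\lambda:d_z(q\lambda c_x)\leqslant\eta\}\geqslant\rho/4
\]
for all $z=x+iy$ such that $y$ is small enough and $X_z\in U_1$.
\end{proposition}

\begin{proposition}\label{repel}
There is a neighborhood $U_2$ of $Y$ with the following property. If $c_x$ is a clock and $I$ is a compact interval on which $\pr c_x\notin\Lambda$, then
\[
\lim_{\eta\to0}\ \limsup_{T\to\infty}\ \Av_{I,T}\one[X_z\in U_2,\ d_z(c_x)\leqslant\eta]=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{nonres} assuming the propositions]
Suppose that $E$ is a bounded set of $\rho$-resonant slopes with $|E|>0$. Let $U\subset U_1\cap U_2$ be an open neighborhood of $Y$, and set
\[
\Phi_{\eta,T}(\lambda)=\Av_{E,T}\one[X_z\in U,\ d_z(q\lambda c_x)\leqslant\eta].
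\]
Proposition~\ref{attract}, dominated convergence in $x$, and \eqref{equi} give
\[
\liminf_{T\to\infty}\int\Phi_{\eta,T}\,d\nu\geqslant\frac\rho4\,|E|\,\mu(U)>0\qquad\text{for every }\eta>0 .
\]
For $\nu$-almost every $\lambda$, all but an arbitrarily small part of $E$ is covered by finitely many compact intervals on which $q\lambda\pr c_x\notin\Lambda$. So Proposition~\ref{repel} gives $\lim_\eta\limsup_T\Phi_{\eta,T}(\lambda)=0$. Since $0\leqslant\Phi_{\eta,T}\leqslant|E|$, this contradicts Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{attract}]
Fix an integer $J\geqslant 8g/\rho$. Choose a relatively compact neighborhood $U_1$ of $Y$, inside a period chart, on which $C_1,\dots,C_J$ persist with areas greater than $a$ and holonomies in a compact subset of the upper half plane. Let $w_1,\dots,w_r$ be a basis of $W\cap H_1(Y,\Z)$. By Lemma~\ref{cylinders}, there is $q$ such that each $qw_i$ is an integer combination of any $2g$ of the classes $\gamma_1,\dots,\gamma_J$.

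Suppose that $X_z\in U_1$. Viewed on $X$, these $J$ cylinders have circumferences comparable to $y^{-1/2}$ and slopes $x+O(y)$. Fix $\eta'>0$. By resonance, when $y$ is small enough, each of the sets
\[
B_j=\{\lambda:\dz{\lambda c_x(\gamma_j)}\leqslant\eta'\},\qquad 1\leqslant j\leqslant J,
\]
has measure at least $\rho/2$. Hence the set of $\lambda$ lying in at least $2g$ of them has measure at least $\rho/2-2g/J\geqslant\rho/4$.

For such $\lambda$, we have $\dz{q\lambda c_x(w_i)}=O(\eta')$ for all $i$. The basis of $\Lambda$ dual to $w_1,\dots,w_r$ has bounded Hodge norm on $U_1$. So $d_z(q\lambda c_x)=O(\eta')$, with a constant independent of $z$, $\lambda$ and $\eta'$. Now take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{repel}]
Let $\cA f(z)$ be the mean of $f$ over the Euclidean circle with center $z=x+iy$ and radius $y/2$. This circle has hyperbolic diameter $\log3$. By Lemma~\ref{hodge}, Hodge norms on it differ from those at $z$ by a factor less than 2.

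\subsubsection*{Step 1:}
There are $\kappa\in(0,1)$ and a neighborhood $U_2$ of $Y$ such that, for every nonzero $c\in H$, the function $v(z)=\log\Vert c\Vert_z$ satisfies
\begin{equation}\label{gain}
\cA v(z)-v(z)\geqslant\kappa\,\one[X_z\in U_2].
\end{equation}
The left side is nonnegative by Lemma~\ref{hodge}. It is a continuous function of the pair $(X_z,c)$ and is unchanged when $c$ is scaled. By compactness of the unit sphere of $H$, it suffices to show that it is positive at $(Y,c)$.

Since $c$ does not vanish on $W$, we have $c(\gamma_j)\neq0$ for some $j$. If $C_j$ has circumference $\ell$ on $Y_w$, the Cauchy--Schwarz inequality on its closed leaves shows that the squared Hodge norm of $c$ on $Y_w$ is at least $a\,c(\gamma_j)^2/\ell^2$. We can make $\ell$ arbitrarily small by varying $w$. So the logarithm of this norm is a nonconstant analytic function of $w$. By Lemma~\ref{hodge}, its Laplacian is positive on a dense set, and the mean value inequality is strict.

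\subsubsection*{Step 2:}
Set $u(z)=-\log d_z(c_x)$. Below, implied constants may depend on $I$ and the clock. For $x$ in a small neighborhood of $I$ and $y\leqslant1$, Lemma~\ref{hodge} gives
\begin{equation}\label{floor}
d_z(c_x)\geqslant y^{1/2}d_{x+i}(c_x)\geqslant\mathrm{const}\cdot y^{1/2}.
\end{equation}
Let $z'=x'+iy'$ lie on the circle around $z$. We claim that $\Vert\pr(c_{x'}-c_x)\Vert_{z'}=O(y^{3/2})$. This is trivial for a constant clock. Otherwise, the derivative of $h_x$ is a bounded multiple of $\Re\omega+x\Im\omega=y^{1/2}\Re\omega_z$. So the linear term of the Taylor expansion has norm $O(y\cdot y^{1/2})$. The remainder has norm $O(y^2\cdot y^{-1/2})$ by Lemma~\ref{hodge}. This proves the claim.

Together with \eqref{floor}, the claim gives
\begin{equation}\label{freeze}
u(z')=-\log d_{z'}(c_x)+O(y).
\end{equation}
In particular, there is $t_0$ such that $|u(z')-u(z)|\leqslant1$ whenever $x\in I$ and $t\geqslant t_0$.

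\subsubsection*{Step 3:}
For $R\geqslant0$, set $u_R=\max(u-R,0)$. We claim that for $x\in I$ and $t\geqslant t_0$, uniformly in $R$,
\begin{equation}\label{drift}
\cA u_R-u_R\leqslant-\kappa\,\one[X_z\in U_2,\ u>R+1]+\one[|u-R|\leqslant1]+2\cdot\one[\sys\leqslant10e^{-R}]+O(y).
\end{equation}
The left side is always at most 1, and it vanishes if $u(z)<R-1$. So we may assume that $u(z)>R+1$ and $\sys(z)>10e^{-R}$. Let $n\in\Lambda$ be the point nearest to $\pr c_x$ at $z$, and put $c=\pr c_x-n\neq0$. On the circle, $c$ has norm less than $2e^{-R}$, while nonzero vectors of $\Lambda$ have norm greater than $5e^{-R}$. Hence $d_{z'}(c_x)=\Vert c\Vert_{z'}$ there. Also $u_R=u-R$ on the circle. So \eqref{drift} follows from \eqref{gain} and \eqref{freeze}.

\subsubsection*{Step 4:}
We bound the integral of the left side of \eqref{drift} from below. The function
\[
G(t)=\int_Iu_R(x+ie^{-2t})\,dx
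\]
is nonnegative and $|I|$-Lipschitz, and $G(t_0)$ is bounded independently of $R$. The point at angle $\vartheta$ on the circle has coordinates
\[
x'=x+\tfrac y2\cos\vartheta,\qquad t'=t+\delta(\vartheta),\qquad\text{where }\delta(\vartheta)=-\tfrac12\log(1+\tfrac12\sin\vartheta).
\]
The mean $\bar\delta$ of $\delta$ is positive by Jensen's inequality. By \eqref{floor}, shifting $I$ by at most $y/2$ changes the integral of $u_R$ by $O((1+t)e^{-2t})$, which is integrable in $t$. Therefore, uniformly in $R$,
\begin{align*}
\int_{t_0}^T\!\!\int_I(\cA u_R-u_R)\,dx\,dt
&=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{t_0}^T\bigl(G(t+\delta(\vartheta))-G(t)\bigr)\,dt\,d\vartheta+O(1)\\
&=\bar\delta\,G(T)+O(1)\geqslant-O(1).
\end{align*}

\subsubsection*{Step 5:}
Integrate \eqref{drift}, divide by $T$, and average over $R\in[R_0,2R_0]$. For each $z$, the condition $|u(z)-R|\leqslant1$ holds on an interval of $R$ of length 2. We get
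\[
\kappa\,\Av_{I,T}\one[X_z\in U_2,\ u>2R_0+1]\leqslant\frac{2|I|}{R_0}+2\Av_{I,T}\one[\sys\leqslant10e^{-R_0}]+O(1/T).
\]
Let $T\to\infty$ and then $R_0\to\infty$. The middle term tends to zero by \eqref{equi}, because $\sys$ is bounded below on compact sets. This proves the proposition.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity times}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The spectral measure $\sigma_{F,x}$ of $F\in L^2(X)$ is defined by $\langle F\circ\varphi^x_s,F\rangle=\int e^{2\pi i\lambda s}\,d\sigma_{F,x}(\lambda)$.

\begin{theorem}\label{singular}
Let $\nu$ be a finite measure on $\R$ with $\nu\{0\}=0$. For almost every $x$, all spectral measures of $\varphi^x$ are singular to $\nu$.
\end{theorem}

\begin{proof}
Set $\epsilon=a/4$. Suppose that $\varphi^x$ is ergodic and that the conclusion fails for $x$. A spectral projection gives a unit vector whose spectral measure is absolutely continuous with respect to $\nu$. Approximate this vector by a Lipschitz function $F$ of norm 1, and approximate its spectral measure by a probability measure $\nu_0\ll\nu$. We can take both from fixed countable sets. By the ergodic theorem, for some integer $L$,
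\begin{equation}\label{E}
\Vert\sigma_{F,x}-\nu_0\Vert\leqslant\epsilon,
\qquad
\Big\Vert\frac1L\int_0^L|F|^2\circ\varphi^x_s\,ds-1\Big\Vert_{L^1}\leqslant\epsilon,
\end{equation}
where the first norm is total variation. These are closed conditions on $x$. So if the theorem fails, there are $F$, $\nu_0$ and $L$ for which \eqref{E} holds on a set $E$ of positive measure. We show that every density point $x$ of $E$ is $\frac a2$-resonant for the clock $h_x$ and the measure $\nu_0$.

Take cylinders $C_k$ on $X$ as in Definition~\ref{resonant}. Since $x$ is a density point, there are $x_k\in E$ that differ from the slope of $C_k$ by $o(\ell_k^{-2})$. Fix an integer $K\geqslant1$. In time $K\ell_k$, an orbit of $\varphi^{x_k}$ drifts away from a closed leaf of $C_k$ by $o(1/\ell_k)$. So, apart from a set of area $o(1)$, points of $C_k$ stay in $C_k$ for this time, and they return within $o(1)$ of their starting points at the times $\ell_k,\dots,K\ell_k$. Using the second condition in \eqref{E} for $x_k$, we obtain
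\[
\Big\Vert\frac1K\sum_{j=0}^{K-1}F\circ\varphi^{x_k}_{j\ell_k}\Big\Vert_{L^2}^2\geqslant\int_{C_k}|F|^2-o(1)\geqslant a-\epsilon-o(1).
\]
By the spectral theorem, for any $\eta>0$ the left side is at most
\[
\sigma_{F,x_k}\{\lambda:\dz{\lambda\ell_k}\leqslant\eta/2\}+(K\eta)^{-2}.
\]
Use the first condition in \eqref{E}, let $k\to\infty$, and then let $K\to\infty$. This gives
\[
\liminf_{k\to\infty}\nu_0\{\lambda:\dz{\lambda\ell_k}\leqslant\eta/2\}\geqslant a-2\epsilon=a/2 .
\]
Finally, $h_x(\gamma_k)=\ell_k\cos(O(\ell_k^{-2}))=\ell_k+o(1)$. So $x$ is $\frac a2$-resonant.

The curve $x\mapsto h_x\in H$ is bounded and injective. Hence for $\lambda\neq0$, only finitely many $x$ satisfy $q\lambda h_x\in\Lambda$. Since $\nu_0\{0\}=0$, we have contradicted Theorem~\ref{nonres}.
\end{proof}

Since $\nu$ is arbitrary, the theorem also holds for the directions $-e_x$ and for surfaces of any area.

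%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Joinings in families}\label{families}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Call a flow $\psi$ {\em tame} if there is a finite measure $\nu$ with $\nu\{0\}=0$ such that, in almost every ergodic component of $\psi$, the spectral measures of all functions of mean zero are absolutely continuous with respect to $\nu$. Ergodic flows are tame. So is any flow whose ergodic components fall into countably many isomorphism classes.

\begin{lemma}\label{rational}
Let $P$ be rational, let $(\psi,m)$ be tame, and let $\xi$ be a joining of $\varphi^P$ and $\psi$. For bounded measurable $f$ and $f'$,
\[
\Big|\int f\otimes f'\,d\xi-\int f\,dm_P\int f'\,dm\Big|\leqslant\Vert f'\Vert_\infty\,\sup_v\Big|\int f\,dm_{P,v}-\int f\,dm_P\Big| .
\]
If $\psi$ is ergodic, then $\xi=m_P\times m$.
\end{lemma}

\begin{proof}
Write $m_e$ for the ergodic components of $m$. Disintegrate $\xi$ over the invariant pair $(Dv,e)$. Almost every conditional measure $\xi_{v,e}$ is invariant. For fixed $Dv$, the first marginals of these measures average to $m_{P,v}$. This measure is ergodic for almost every $v$, so almost all of the first marginals equal $m_{P,v}$. In the same way, the second marginal is $m_e$.

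By Theorem~\ref{singular}, for almost every $v$ the spectral measures for $m_{P,v}$ are singular to $\nu$. Functions with mutually singular spectral measures are orthogonal in every joining \cite{HP}. Hence $\xi_{v,e}=m_{P,v}\times m_e$ almost surely. Both assertions follow by integration.
\end{proof}

\begin{definition}
Let $A$ be a metric space and $Z$ a Polish space. Flows $(\psi^\alpha,m_\alpha)$ on $Z$, for $\alpha\in A$, form a {\em continuous family} if for every $s$, the law of $(p,\psi^\alpha_s\,p)$ under $m_\alpha$ depends continuously on $\alpha$ in the weak topology.
\end{definition}

The billiard flows $\varphi^P_{cs}$ form a continuous family in $(P,c)\in\cP\times(0,\infty)$. Indeed, almost every orbit segment of a given length has its endpoints inside $P$ and has finitely many collisions, all transverse and away from the vertices. Such a segment varies continuously with the polygon and the length. Dominated convergence gives the claim.

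\begin{lemma}\label{closed}
Take a convergent sequence of parameters in each of two continuous families, and let $\xi_k$ be joinings of the corresponding flows. Then a subsequence of $\xi_k$ converges to a joining of the two limit flows.
\end{lemma}

\begin{proof}
The marginals converge, so the $\xi_k$ are tight, and we may assume that $\xi_k\to\xi$. Fix $s$, and consider the law under $\xi_k$ of $(p,\psi_s\,p,p',\psi'_s\,p')$. These laws are also tight. In any limit, the first two coordinates lie on the graph of the time $s$ map of the first limit flow. The same is true of the last two coordinates and the second flow. The first and third coordinates have joint law $\xi$, and so do the second and fourth. Hence $\xi$ is invariant.
\end{proof}

\begin{theorem}\label{family}
Let $(\psi^\alpha)_{\alpha\in A}$ be a continuous family of tame flows, with $A$ a countable union of compact sets. For generic $P\in\cP$, the flow $\varphi^P$ is disjoint from every $\psi^\alpha$.
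\end{theorem}

\begin{proof}
We may assume that $A$ is compact. For $f\in C_c(\R^2\times S^1)$ and $f'$ bounded and continuous on $Z$, set
\[
\Theta_{f,f'}(P)=\sup\Big|\int f\otimes f'\,d\xi-\int f\,dm_P\int f'\,dm_\alpha\Big| ,
\]
where the supremum is over all $\alpha\in A$ and all joinings $\xi$ of $\varphi^P$ and $\psi^\alpha$. By Lemma~\ref{closed}, $\Theta_{f,f'}$ is upper semicontinuous. So $\{\Theta_{f,f'}<\epsilon\}$ is open for every $\epsilon>0$.

If $P$ is rational, then each orbit $Dv$ is invariant under rotation by $2\pi/N(P)$. By Lemma~\ref{rational} and the uniform continuity of $f$, we have $\Theta_{f,f'}(P)<\epsilon$ once $N(P)$ is large. So $\{\Theta_{f,f'}<\epsilon\}$ is dense. Intersect these sets over rational $\epsilon>0$ and over a countable family of pairs $(f,f')$ that determines measures on the product.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}\label{proofs}
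%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Changing the speed of one flow in a joining is equivalent to changing the speed of the other. So it suffices to include the speed among the parameters of each family below.

First apply Theorem~\ref{family} to the identity flow on two points, and to the rotation flows on the circle. Disjointness from the former is ergodicity. An ergodic flow that is disjoint from the latter has no nonzero eigenvalue. Thus the generic $\varphi^P$ is weakly mixing.

\begin{proof}[Proof of Theorem~\ref{main}]
Realize $(\psi,m)$ as a continuous flow on a compact metric space. The ergodic decomposition $m=\int m_e\,de$ is a Borel measure on the set of ergodic measures. By inner regularity, it is carried by a countable union $A$ of compact sets of ergodic measures. The flows $(\psi_{cs},m_e)$, with $m_e\in A$ and $c>0$, form a continuous family of ergodic flows. So the generic $\varphi^P$ is ergodic and disjoint from all of them.

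Let $\xi$ be a joining of such a $\varphi^P$ with $(\psi_{cs},m)$, and disintegrate it over $e$. Since $m_P$ is ergodic, almost every $\xi_e$ has marginals $m_P$ and $m_e$. Hence $\xi_e=m_P\times m_e$, and $\xi=m_P\times m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cantor}]
Let $\mathcal R\subset\cP\times\cP$ be the set of pairs whose flows are disjoint at all speeds. By Lemma~\ref{closed}, applied as in Theorem~\ref{family} to compact intervals of speeds, $\mathcal R$ is a $G_\delta$ set. It is dense by Theorem~\ref{main}. It remains residual when we require both flows to be weakly mixing.

Mycielski's theorem \cite{My} states that, given a residual relation on a perfect Polish space, there is a dense countable union of Cantor sets in which any two distinct points are related. This is the set $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
Every translation flow is isomorphic to a special flow over an interval exchange, with a roof that is constant on each interval. For a fixed permutation, these special flows act on unions of rectangles in $\R^2$, and they form a continuous family in the lengths and heights. Each has finitely many non-periodic ergodic components, and its periodic orbits have finitely many periods \cite{MT}. So each is tame. There are countably many permutations, and (1) follows from Theorem~\ref{family}.

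The triangles that are neither rational nor Liouville form the set
\[
\bigcup_{k\geqslant1}\bigl\{(\alpha,\beta):\ \max(\dz{q\alpha},\dz{q\beta})\geqslant q^{-k}\text{ for all }q\geqslant2\bigr\}.
\]
This is a countable union of compact subsets of the space of triangles. By \cite{O1}, the billiard flow in every triangle with an irrational angle is ergodic. So Theorem~\ref{family} applies to these triangles. Finally, by Lemma~\ref{rational}, a rational triangle is disjoint from every ergodic flow, and in particular from the generic $\varphi^P$. This proves (2).
\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The billiard map}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this appendix, we prove Theorem~\ref{map}. The billiard map acts on pairs $(p,v)$, where $p\in\partial P$ and $v$ is an inward unit vector. It preserves the probability measure proportional to $\langle v,n(p)\rangle\,dp\,dv$, where $n(p)$ is the inward normal. There are two differences from the flow. The clock now counts collisions, and rational eigenvalues need a separate argument.

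Let $P$ be rational with $N(P)$ a power of 2, and let $X=X_P$, scaled to have area 1. Let $\Gamma\subset X$ be the union of the edges of the copies of $P$. Fix an open interval $I$ of slopes transverse to all the edges. Finitely many such intervals cover almost all slopes. For $x\in I$, the billiard map restricted to the directions $De_x$ is the first return map $T_x$ of $\varphi^x$ to $\Gamma$. It preserves the normalized transverse measure $\mu_x$.

Orient the edges so that the flow crosses them positively. Every angle of $P$ is $\pi p/q$ in lowest terms with $p$ odd. At a corresponding vertex of $\Gamma$, the edges leave in directions $\beta+k\pi p/q$, with $k$ taken mod $2q$, and $k\mapsto k+q$ reverses the direction. So half of these edges are incoming and half are outgoing. Thus $\Gamma$ is a cycle. Its dual class $b\in H^1(S,\Z)$ counts crossings. The form $\Re\omega+x\Im\omega\in H$ has nonzero integral over $\Gamma$, so $\pr b$ is a nonzero rational vector.

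\begin{lemma}\label{irrational}
Let $\nu$ be a finite measure on $\R/\Z$ that gives no mass to the rationals. For almost every $x\in I$, all spectral measures of $T_x$ are singular to $\nu$.
\end{lemma}

\begin{proof}
We follow the proof of Theorem~\ref{singular}. Return times to $\Gamma$ are bounded above. So there is $a'>0$ such that a cylinder with slope $x\in I$ and area greater than $a$ meets $\Gamma$ in $\mu_x$-measure at least $a'$. Set $\epsilon=a'/4$. If the lemma fails, we again find a Lipschitz function $F$ on $\Gamma$, a probability measure $\nu_0\ll\nu$, and a set $E\subset I$ of positive measure on which the discrete form of \eqref{E} holds for $(T_x,\mu_x)$.

Let $x$ be a density point of $E$, and choose $C_k$, $x_k$ and $K$ as before. The set $C_k\cap\Gamma$ consists of $O(\ell_k)$ arcs. Discarding length $o(1/\ell_k)$ at the ends of each arc removes measure $o(1)$. The orbit of any remaining point $p$ stays in $C_k$ for $K$ turns. After $j\leqslant K$ turns, it meets the same arc within $o(1)$ of $p$. Closing it up along this arc gives a loop in the class $j\gamma_k$. Since all crossings are positive, the number of returns to $\Gamma$ is exactly $j\,b(\gamma_k)$.

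The estimates of Theorem~\ref{singular} now apply with $b(\gamma_k)$ in place of $\ell_k$ and $a'$ in place of $a$. So $x$ is $\frac{a'}2$-resonant for the constant clock $b$ and the measure $\nu_0$, viewed on $[0,1)$. For irrational $\lambda$, we have $q\lambda\pr b\notin\Lambda$. This contradicts Theorem~\ref{nonres}.
\end{proof}

Let $\beta_1,\beta_2,\beta_3$ be the directions of the first three sides of a polygon, and put $\beta_0=\beta_1-\beta_2+\beta_3$. Call the polygon {\em regular for counting} if one of the six lines through the origin with directions
\[
\beta_0\pm(\beta_i-\beta_j),\qquad 1\leqslant i<j\leqslant3,
\]
differs from the other five. This is an open and dense condition in $\cP$. For right triangles, it excludes only the isosceles one.

The orbit $De_x$ is a union of two orbits of the rotation subgroup of $D$. Let $\chi$ be the function equal to $1$ on one of them and to $-1$ on the other. It is an eigenfunction of $T_x$ with eigenvalue $-1$.

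\begin{lemma}\label{roots}
Suppose that $P$ lies in a small neighborhood of a polygon that is regular for counting, and that $N(P)$ is a large enough power of 2. For almost every $x\in I$, any eigenfunction of $T_x$ whose eigenvalue is a root of unity is a multiple of $1$ or of $\chi$.
\end{lemma}

\begin{proof}
Let $F\neq0$ be an eigenfunction whose eigenvalue $\zeta$ has order $r$. Extend $F$ to $X$ so that it is constant along orbits between collisions. Form the $r$-fold cover of $X$ in which the sheet number $j\in\Z/r\Z$ increases by 1 at each positive crossing of $\Gamma$. The function $\zeta^{-j}F$ is invariant under the lifted flow. By \cite{KMS}, for almost every $x$ and all $r$, such a function is constant on each component of the cover. So $F$ is constant on each copy of $P$. That is, $F$ is a function on $De_x$.

If $s_i$ is the reflection in the $i$-th side, then $F(s_iv)=\zeta^{\pm1}F(v)$, with the sign $+$ when $v$ points out through that side. In particular, $F$ never vanishes. The product $s_3s_2s_1$ is the reflection in the line with direction $\beta_0$, so its square is the identity. Applying these six reflections in turn gives $\zeta^{k(v)}=1$ for all $v\in De_x$, where $k(v)$ is a sum of six signs.

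These signs change across the lines with directions $\beta_1$, $2\beta_1-\beta_2$, $2\beta_1-2\beta_2+\beta_3$, and their reflections in $\beta_0$. These are the six lines above. So $k$ jumps by $\pm2$ across one of them. When $N(P)$ is large, $De_x$ meets both arcs adjacent to this jump. Hence $\zeta^2=1$, and $F$ is a multiple of $1$ or of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{map}]
Billiard maps form a continuous family, and Lemma~\ref{closed} holds for transformations with the same proof. We first prove the analog of Theorem~\ref{family} for a compact continuous family of ergodic transformations. It suffices to show that each set $\{\Theta_{f,f'}<\epsilon\}$ is dense.

Take $P$ as in Lemma~\ref{roots}, and a joining of its billiard map with a member $T'$ of the family. Since $T'$ is ergodic, the joining disintegrates into joinings of the maps $T_x$ with $T'$. Subtract from $f'$ its mean, and let $\nu$ be the spectral measure of the result. In $L^2(\mu_x)$, write
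\[
f=\langle f,1\rangle+\langle f,\chi\rangle\,\chi+f_x .
\]
For almost every $x$, the spectral measure of $f_x$ gives no mass to the rationals, by Lemma~\ref{roots}. It is singular to the rest of $\nu$, by Lemma~\ref{irrational}. So only the middle term can correlate with $f'$, and
\[
\Theta_{f,f'}(P)\leqslant2\Vert f'\Vert_\infty\,\sup_x|\langle f,\chi\rangle_{L^2(\mu_x)}| .
\]
Up to normalization, $\langle f,\chi\rangle$ is the difference of two Riemann sums of mesh $2\pi/N(P)$ for the same continuous function of the direction. So it tends to zero as $N(P)\to\infty$, uniformly in $x$ and locally uniformly in $P$. This proves density.

The billiard map is ergodic whenever the flow is, so it is generically ergodic. Disjointness from an arbitrary $T$ now follows by ergodic decomposition, as in the proof of Theorem~\ref{main}.

For weak mixing, apply the same argument to the compact family of all rotations of the circle with Lebesgue measure. For a rational rotation, we also disintegrate over its ergodic components, as in Lemma~\ref{rational}. These components are all isomorphic, so one measure $\nu$ serves for all of them. The bound on $\Theta_{f,f'}$ then acquires the extra term $\Vert f'\Vert_\infty\sup_{x,x'}|\int f\,d\mu_x-\int f\,d\mu_{x'}|$, which also tends to zero as $N(P)\to\infty$. So the generic billiard map is ergodic and disjoint from every rotation. Hence it is weakly mixing.
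\end{proof}

\end{document}
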